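# The logarithm in Erdős's two problems on lacunary sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peres and Schlag proved that if $n_{j+1}>(1+\varepsilon)n_j$, then some $\theta$ satisfies $\inf_j\|n_j\theta\|\gg\varepsilon/\log(1/\varepsilon)$. They deduced that the distance graph of $(n_j)$ has chromatic number $O(\varepsilon^{-1}\log(1/\varepsilon))$. Moshchevitin conjectured that the first bound is not optimal. We prove this, obtaining $\varepsilon/\sqrt{\log(1/\varepsilon)}$ even with arbitrary shifts. We also determine the largest possible chromatic number up to a factor $C^{\log^*(1/\varepsilon)}$. In contrast, we show that the Peres–Schlag bound $1/(M\log M)$ for unions of $M$ lacunary sequences is sharp.

## 1. Introduction

We write $\|x\|$ for the distance from $x$ to the nearest integer, taking the maximum over coordinates for vectors. We put $e(x)=e^{2\pi ix}$ and $\log=\log_2$. The number of iterations of $\log$ needed to make $x$ at most $1$ is $\log^*x$. The constants $c,C,C_i$ and all implied constants are positive and absolute.

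Let $0<\varepsilon\le 1/4$. An increasing sequence of positive numbers is **$\varepsilon$-lacunary** if $n_{j+1}>(1+\varepsilon)n_j$ for all $j$. It is **$M$-sparse** if $n_{j+M}>2n_j$ for all $j$, that is, if every interval $[y,2y]$ contains at most $M$ terms. The $M$-sparse sequences are exactly the unions of $M$ sequences whose consecutive ratios exceed $2$. An $\varepsilon$-lacunary sequence is $\lceil1/\varepsilon\rceil$-sparse.

For $S\subset\mathbb N$, let $\chi(S)$ be the chromatic number of the graph on $\mathbb Z$ that joins $x$ and $y$ when $|x-y|\in S$. Define
$$\delta(\varepsilon)=\inf_{(n_j)}\sup_\theta\inf_j\|n_j\theta\|,\qquad \delta^*(\varepsilon)=\inf_{(n_j),(\gamma_j)}\sup_\theta\inf_j\|n_j\theta-\gamma_j\|,\qquad \chi(\varepsilon)=\sup_{(n_j)}\chi(\{n_j\}).$$
Here $(n_j)$ runs over $\varepsilon$-lacunary integer sequences and $(\gamma_j)$ over real sequences.

### Previous results

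The study of $\delta$ and $\chi$ goes back to two problems of Erdős; see [PS] for the history. De Mathan and Pollington showed that $\delta(\varepsilon)>0$. Katznelson [K] proved $\delta(\varepsilon)\gg\varepsilon^2/\log(1/\varepsilon)$ and observed that $\chi(\varepsilon)\ll1/\delta(\varepsilon)$. Akhunzhanov and Moshchevitin obtained $\delta(\varepsilon)\gg\varepsilon^2$.

To my knowledge, the best bounds are still those of Peres and Schlag [PS] (see also [PeSe, §7.3]):
$$\frac{\varepsilon}{\log(1/\varepsilon)}\ll\delta(\varepsilon)\ll\varepsilon,\qquad \frac1\varepsilon\ll\chi(\varepsilon)\ll\frac{\log(1/\varepsilon)}{\varepsilon}.\tag{1}$$
The bounds without a logarithm come from sequences beginning $1,2,\dots,\lfloor1/\varepsilon\rfloor$. The others follow from [PS, Theorem 3.1]: every $M$-sparse integer sequence, $M\ge4$, admits a $\theta$ with
$$\inf_j\|n_j\theta\|\ge\frac1{240\,M\log M}.\tag{2}$$

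Dubickas noted that the lower bound for $\delta$ also holds with shifts. In his list of open problems, Moshchevitin [Mo, §1.5] conjectures that the homogeneous bound can be improved. He also raises the possibility that it is optimal when arbitrary shifts are allowed.

### New results

**Theorem A.** Let $(\lambda_j)$ be an $\varepsilon$-lacunary, $M$-sparse sequence of positive reals, and let $(\gamma_j)$ be any real sequence. There is $\theta\in\mathbb R$ such that
$$\|\lambda_j\theta-\gamma_j\|\ge\frac{c}{M\sqrt{\log(1/\varepsilon)}}\qquad\text{for all }j.$$
In particular, $\delta(\varepsilon)\ge\delta^*(\varepsilon)\gg\varepsilon/\sqrt{\log(1/\varepsilon)}$.

This proves Moshchevitin's conjecture, and shows that the inhomogeneous bound is not optimal either.

**Theorem B.** $\chi(\varepsilon)\le \varepsilon^{-1}\,C^{\log^*(1/\varepsilon)}$.

The extra factor grows more slowly than every fixed iterate of the logarithm.

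**Theorem C.**

1. For every $M\ge2$ there is an $M$-sparse integer sequence such that $\liminf_j\|n_j\theta\|\le C/(M\log M)$ for every real $\theta$. Thus (2) is sharp up to the constant.
2. $\delta(\varepsilon)=\delta^*(\varepsilon)$.
3. For every $\eta>0$ there is $\kappa>0$ with the following property. For all large $M$, some $M$-sparse, $(\kappa/M)$-lacunary integer sequence satisfies $\liminf_j\|n_j\theta\|\le\eta/M$ for every real $\theta$.

By part 3, the bound in Theorem A cannot be replaced by $c/M$, even if $\varepsilon M$ tends to zero arbitrarily slowly. I do not determine whether $\delta(\varepsilon)\asymp\varepsilon$, or whether $\chi(\varepsilon)\asymp1/\varepsilon$.

### Method

Our arguments have points in common with the method of Bugeaud and Zhang [BZ], which descends from Khintchine, Cassels and Bugeaud–Laurent. It has two parts. The first is a quantitative Kronecker theorem: the absence of good homogeneous approximations lets one approximate every target [BZ, Lemma 4.1]. The second thins a sequence of frequencies and avoids the resulting resonant sets by a Cantor construction [BZ, §6].

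We use an elementary one-dimensional fact resembling the first part to encode arbitrary shifts as small perturbations of the frequencies, which gives Theorem C. For Theorem B we iterate a thinning step, each thinning being produced by a Cantor construction in dimension three. For Theorem A we add to a Cantor construction auxiliary sets that control approximate rational relations between the frequencies. These constructions use the one-sided local lemma of [PS]. The only deep external input is a bound for GCD sums, stated in §5.

## 2. Transference and the proof of Theorem C

A **$\delta$-cover** is a finite family of pairs $(\lambda_i,\gamma_i)\in\mathbb N\times\mathbb R$ such that every real $x$ satisfies $\|\lambda_ix-\gamma_i\|\le\delta$ for some $i$. The frequencies $\lambda_i$ may repeat.

**Lemma 1 (transference).** Let $(\lambda_i,\gamma_i)$ be a $\delta$-cover and let $0<\rho<1$. There is a set $S\subset\mathbb N$ such that $\liminf_{s\in S}\|s\theta\|\le\delta$ for every $\theta$. It is a union of finite blocks $S_1,S_2,\dots$ with $\min S_{l+1}>4\max S_l$. Each block is a singleton or has the form $\{K\lambda_i+m_i\}_i$, where $K\in\mathbb N$ and the $m_i$ are distinct integers in $(0,\rho K)$.

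*Proof.* Fix $Q\ge2$. It suffices to find finitely many blocks, as large and as widely spaced as we wish, such that every $\theta$ has $\|s\theta\|\le\delta+1/Q$ for some $s$ in one of them. We then do this successively for $Q=2,3,\dots$.

The first block is $\{n_0\}$, where $n_0$ is a large multiple of $Q!$. It remains to treat the compact set
$$\Theta=\{\theta\in\mathbb R/\mathbb Z:\|n_0\theta\|\ge1/Q\}.$$
A point $\theta_0\in\Theta$ is irrational or has denominator greater than $Q$. In either case, $\|m\theta_0+\gamma\|<1/Q$ has infinitely many solutions $m\in\mathbb N$ for every $\gamma$. Hence there are distinct $m_i\in\mathbb N$ such that $\|m_i\theta+\gamma_i\|<1/Q$ for all $i$ and all $\theta$ in a neighbourhood of $\theta_0$.

For such $\theta$ and **every** $K\in\mathbb N$, the covering property at $x=K\theta$ gives an $i$ with
$$\|(K\lambda_i+m_i)\theta\|\le\|\lambda_ix-\gamma_i\|+\|m_i\theta+\gamma_i\|\le\delta+1/Q.$$
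Finitely many of these neighbourhoods cover $\Theta$. Take one block for each, with rapidly increasing values of $K$. ∎

The next lemma is a weak form of known results on unavoidable sets of words [My]. Its proof is the "winnowing" argument of [SWA].

**Lemma 2.** Let $r$ be large and $N=2^r$. There is $U\subset\{0,\dots,N-1\}$ with $|U|\le5N/r$ such that, for every real $x$, there are $0\le j<r$ and $u\in U$ with $\{2^jx\}\in[u/N,(u+1)/N)$.

*Proof.* Identify $u$ with a binary word of length $r$. Put $k=\lceil r/2\rceil$ and $w=r-k+1$, so that the word has $w$ factors of length $k$. Given a linear order on $\{0,1\}^k$, let $U$ consist of the words whose first or last factor is minimal among these $w$ factors.

In a random word, the factors at two different positions agree with probability $2^{-k}$. For a random order, a word with distinct factors belongs to $U$ with probability $2/w$. So some order gives $|U|/N\le2/w+w^22^{-k}\le5/r$.

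In the binary expansion of $\{x\}$, consider the factors at positions $0,\dots,2w-2$, and let $p$ be the position of a minimal one. Take $j=p$ if $p<w$, and $j=p-w+1$ otherwise. The word of length $r$ at position $j$ belongs to $U$. ∎

**Proof of C(1).** We may assume $M$ is large. Let $r$ be maximal with $10\cdot2^r/r\le M$, so that $N=2^r\gg M\log M$. By Lemma 2, the pairs $(2^j,u/N)$ with $0\le j<r$ and $u\in U$ form a $(1/N)$-cover. Apply Lemma 1. An interval $[y,2y]$ meets at most one block, and within it at most two values of $j$. It therefore contains at most $2|U|\le M$ elements. ∎

**Proof of C(2).** Clearly $\delta^*(\varepsilon)\le\delta(\varepsilon)$. If $\delta'>\delta^*(\varepsilon)$, then for some $\varepsilon$-lacunary $(n_j)$ and some $(\gamma_j)$ the open sets $\{x:\|n_jx-\gamma_j\|<\delta'\}$ cover $\mathbb R/\mathbb Z$. Apply Lemma 1 to a finite subcover. For small $\rho$ the resulting set is $\varepsilon$-lacunary, so $\delta(\varepsilon)\le\delta'$. ∎

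**Proof of C(3).** Fix $r,N,U$ as in Lemma 2. Let $R\ge N$ be an integer and put $\delta=1/(NR)$. We construct a $\delta$-cover with distinct frequencies.

Begin with the pairs $(q,0)$, $1\le q\le R$, and let $x$ be a point that they do not cover. The lattice
$$\Gamma_x=\{(a/R,\ R(ax-b)):a,b\in\mathbb Z\}$$
has covolume $1$. By Dirichlet's theorem it has a primitive vector $v=(q/R,R(qx-p))$ with $1\le q\le R$ and $|v|\le\sqrt2$. Since $x$ is not covered, $|v|\ge1/N$. Complete $v$ to a basis $v,v'$ with $\det(v,v')=1$ and $|v'|\le N+1$.

For $u\in U$, the parallelogram
$$\Pi_u=\{\alpha v+\beta v':0\le\alpha\le1,\ u/N\le\beta\le(u+1)/N\}$$
has area $1/N$ and bounded perimeter. Hence $\bigcup_u\Pi_u$ is covered by $O(N|U|)$ axis-parallel squares of side $1/N$. Translate the $i$-th square ($i\ge1$) by a vector of $\Gamma_x$ so that its centre is within $2N$ of $(10Ni,0)$. Then enclose it in an axis-parallel square of side $2/N$ with vertices in $N^{-1}\mathbb Z^2$.

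The new squares have disjoint projections to the first axis, contained in $(0,P)$ for an integer $P=P(N)$. As $x$ varies, the number of families of squares that occur is at most some $T=T(N)$. Index these families by integers $0\le l<T$.

Let $A_l$ be the set of integers $a$ such that $a/R$ lies in the projection of a square of family $l$. Let $R\gamma_{l,a}$ be the height of the centre of that square. Then $A_l\subset(0,PR)$ and $|A_l|\ll R|U|$.

Suppose $x$ has family $l$. By Lemma 2 there is $0\le j<r$ such that $y=2^{lr+j}PRx$ satisfies $\{qy\}\in[u/N,(u+1)/N)$ for some $u\in U$. The $v'$-coordinate of $(0,Ry)$ is $\det(v,(0,Ry))=qy$. So $(0,Ry)$ is congruent modulo $\Gamma_x$ to a point of $\Pi_u$, and hence to a point in a square of family $l$. This gives $a\in A_l$ with $\|y+ax-\gamma_{l,a}\|\le\delta$.

We therefore obtain a $\delta$-cover by adding the pairs
$$(2^{lr+j}PR+a,\ \gamma_{l,a}),\qquad 0\le j<r,\quad a\in A_l,$$
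for all $l$. Its frequencies are distinct integers not exceeding $2^{Tr}PR$. Each interval $[y,3y]$ contains at most $C_0RN/r$ of them.

For large $M$ take $R=\lfloor Mr/(C_0N)\rfloor$, and apply Lemma 1 with $\rho$ small. The resulting set is $M$-sparse and $(\kappa/M)$-lacunary, where $\kappa>0$ depends only on $r$. Finally $\delta\ll1/(rM)$, and $r$ can be taken arbitrarily large. ∎

## 3. Two tools

A cube of **level $t$** is a half-open dyadic cube of side $2^{-t}$ in $[0,1)^d$. We also write $|\cdot|$ for Lebesgue measure. The first tool is a form of the local lemma in [PS].

**Lemma 3.** For $t\ge1$ let $E_t$ be a union of cubes of level $t$. For $t\geq 0$ put $B_t=[0,1)^d\setminus\bigcup_{s\le t}E_s$. Let $m\ge1$. Suppose that, for each $t\geq1$, the inequalities
$$|B_s|\le2^{(t-s)/m}|B_{t-1}|\qquad(0\le s<t)\tag{3}$$
imply $|E_t\cap B_{t-1}|\le|B_{t-1}|/(2m)$. Then $\bigcap_t\overline{B_t}\ne\emptyset$.

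*Proof.* We have $1-1/(2m)\ge2^{-1/m}$. By induction, (3) holds and $|B_t|\ge2^{-1/m}|B_{t-1}|>0$ for every $t$. Now use compactness. ∎

For an integer $H\ge1$, let $F(y)=\sum_kc_ke(ky)$ be the Fejér kernel, where $c_k=\max(0,1-|k|/H)$. Put $F_0=F-1$. Then
$$F\ge0,\qquad F(y)\ge H/3\quad\text{if }\|y\|\le1/(2H).\tag{4}$$

Call an ordered pair $(\lambda,\lambda')$ of positive reals **$\omega$-resonant of type $(a,b)$** if $a,b$ are coprime integers with
$$1\le a,b<H,\qquad\left|\ln\frac{a\lambda}{b\lambda'}\right|\le\omega.$$
We allow $\lambda=\lambda'$. Distinct positive integers $u,v$ satisfy
$$|\ln(u/v)|\ge1/\max(u,v),\tag{5}$$
so the type is unique when $2\omega<H^{-2}$.

**Lemma 4.** Let $\lambda,\lambda'\ge X>0$, let $\gamma,\gamma'\in\mathbb R$, and let $0<2\omega<H^{-2}$. Then
$$F_0(\lambda x-\gamma)F_0(\lambda'x-\gamma')=R(x)+T(x),$$
where the mean of $T$ over any interval $I$ has modulus at most $4H^2/(\omega X|I|)$. If the pair is not $\omega$-resonant, then $R=0$. If it has type $(a,b)$, then
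$$|R(x)|\le\min\left(\frac{2H}{\max(a,b)},\ \frac1{\|\xi x-\varphi\|}\right),\qquad\xi=a\lambda-b\lambda',\quad\varphi=a\gamma-b\gamma'.$$
Also, the mean of $F_0(\lambda x-\gamma)$ over $I$ has modulus at most $2H/(X|I|)$.

*Proof.* The product equals
$$\sum_{k,k'\ne0}c_kc_{k'}\,e\big(k(\lambda x-\gamma)-k'(\lambda'x-\gamma')\big).$$
For a resonant pair let $R$ consist of the terms with $(k,k')=j(a,b)$, so that
$$R(x)=\sum_{j\ne0}c_{ja}c_{jb}\,e\big(j(\xi x-\varphi)\big).$$
Counting terms gives the first bound on $R$. The coefficients decrease in $|j|$ and are at most $1$, so Abel summation gives the second.

There are at most $4H^2$ other terms, and each has $|k\lambda-k'\lambda'|\ge\omega X$. The remaining assertions follow because the mean of $e(\zeta x)$ over $I$ has modulus at most $1/(|\zeta||I|)$. ∎

## 4. Proof of Theorem B

Let $N$ be a power of $2$. An **$N$-cell** is an interval $[2^{j/N},2^{(j+1)/N})$ with $j\in\mathbb Z$. Call $S\subset\mathbb N$ **$N$-spread** if

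- every $N$-cell contains at most $N^2$ elements of $S$, and
- $|\log(s/s')|\ge N^{-7}$ for all distinct $s,s'\in S$.

**Proposition 5.** There are constants $C_1\geq4$ and $N_0$ with the following property. Let $N\ge N_0$, let $Q$ be the power of $2$ in $[C_1\log N,\,2C_1\log N)$, and put $H=4N/Q$. If $S$ is $N$-spread, then for some $\theta\in\mathbb R^3$ the set
$$S(\theta)=\{s\in S:\|s\theta\|<1/(4H)\}$$
is $Q$-spread.

*Proof.* We choose $N_0$ after $C_1$, so we may assume $Q^7\le N$ and $2\le H\le N$. Multiplying $S$ by a power of $2$ and rescaling $\theta$, we may also assume that all its elements are at least $N^{20}$. Resonance refers to $\omega=N^{-8}$.

*Correlations.* Fix $n$ such that $S$ meets $[2^n,2^{n+1})$. Let $\mathbb E$ denote the mean over a fixed cube of level $n-20\log N$ in $[0,1)^3$. Put
$$\phi_s(\theta)=F(s\theta_1)F(s\theta_2)F(s\theta_3).$$
Let $w(s,s')=\max(a,b)^{-3}$ if $(s,s')$ is resonant of type $(a,b)$, and let $w(s,s')=0$ otherwise. For $s,s'\ge2^n$, Lemma 4 applied in each coordinate gives
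$$\mathbb E\phi_s=1+O(N^{-10}),\qquad\mathbb E\phi_s\phi_{s'}=1+O\big(N^{-10}+H^3w(s,s')\big).\tag{6}$$
Given $s$ and $(a,b)$, the separation of $S$ allows at most one $s'\in S$ of that type. Hence, for $Y\ge1$,
$$\sum_{s'\in S:\ \max(a,b)\ge Y}w(s,s')\le\sum_{k\ge Y}2k\cdot k^{-3}\ll\frac1Y.\tag{7}$$
The convergence of this series is the reason for using three coordinates.

*Failure is rare.* Say that $\theta$ **fails at $n$** if the set $\{s\in S:\|s\theta\|\le1/(2H)\}$ contains either

- (a) more than $Q^2$ elements of some $Q$-cell in $[2^n,2^{n+1})$, or
- (b) elements $s<s'$ with $s\in[2^n,2^{n+1})$ and $\log(s'/s)<Q^{-7}$.

For (a), let $J$ be the part of $S$ in one such cell, so that $|J|\le P:=N^3/Q$. Put $f=\sum_{s\in J}\phi_s$. By (6) and (7),
$$\mathbb E(f-|J|)^2\ll PH^3.$$
If (a) occurs in this cell, then (4) gives $f>Q^2H^3/27>2P$. By Chebyshev's inequality this has probability $O(H^3/P)=O(Q^{-2})$. There are $Q$ cells, so (a) has probability $O(1/Q)$.

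For (b), the number of candidate pairs is at most $N^3\cdot N^2(NQ^{-7}+2)\le3N^6Q^{-7}$. A resonant candidate pair has $a\ne b$, by separation. It also has $|\ln(a/b)|\le2Q^{-7}$, so $\max(a,b)\ge Q^7/2$ by (5). Apply Markov's inequality to the sum of $\phi_s\phi_{s'}$ over the candidate pairs. By (4), (6) and (7), the probability of (b) is
$$\ll H^{-6}\big(N^6Q^{-7}+N^3H^3Q^{-7}\big)\ll1/Q.$$
Thus the points that fail at $n$ occupy a proportion at most $C_2/Q$ of the cube, where $C_2$ does not depend on $C_1$.

*Choice of $\theta$.* Put $t=n+\log H+4$. Let $E_t$ be the union of the cubes of level $t$ all of whose points fail at $n$. For other values of $t$, let $E_t$ be empty. Take $m=20\log N+\log H+4\le22\log N$.

The set $B_{t-m}$ is a union of cubes of level $n-20\log N$. So (3) implies
$$|E_t\cap B_{t-1}|\le\frac{C_2}Q|B_{t-m}|\le\frac{2C_2}Q|B_{t-1}|\le\frac{|B_{t-1}|}{2m},$$
provided $C_1\ge88C_2$. Lemma 3 gives a point $\theta\in\bigcap_t\overline{B_t}$.

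For each $n$ as above, some $\theta'$ within $2^{-t}$ of $\theta$ in each coordinate does not fail at $n$. For $s<2^{n+2}$ we have $\|s\theta-s\theta'\|\le1/(4H)$. Every such $s\in S(\theta)$ therefore has $\|s\theta'\|\le1/(2H)$. Since this holds for each $n$, the set $S(\theta)$ is $Q$-spread. ∎

**Proof of Theorem B.** In the setting of Proposition 5, partition $(\mathbb R/\mathbb Z)^3$ into $(4H)^3$ half-open cubes of side $1/(4H)$. Colour $x\in\mathbb Z$ by the cube containing $x\theta$. Every monochromatic edge has its length in $S(\theta)$. Taking the product with a proper colouring for $S(\theta)$ gives
$$\frac{\chi(S)}{N^3}\le2^{12}\,\frac{\chi(S(\theta))}{Q^3}.$$

Iterate until the parameter falls below $N_0$. For $N_0$ large, two steps take $N$ to at most $\log N$, so there are at most $2\log^*N+O(1)$ steps. The final set has consecutive ratios at least $2^{N_0^{-7}}$, so its chromatic number is $O(1)$ by (1). Hence every $N$-spread set satisfies
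$$\chi(S)\ll N^3\,2^{24\log^*N}.$$

Finally, $\log(1+\varepsilon)\ge\varepsilon$. An $\varepsilon$-lacunary set is therefore $N$-spread for the power of $2$ with $1/\varepsilon\le N^3<8/\varepsilon$. ∎

## 5. Proof of Theorem A

### 5.1 Parameters

Put $L=\max(L_0,\lceil\log(2/\varepsilon)\rceil)$, where $L_0$ is a sufficiently large absolute integer. Distinct terms of the sequence satisfy $|\ln(\lambda/\lambda')|\ge2^{-L}$. The sequence is $2^L$-sparse, so we may assume that $M$ is a power of $2$ with $M\le2^L$. After rescaling, we may assume that all terms are at least $2^{5L^2}$.

Let $\Lambda_n$ be the set of terms in $[2^n,2^{n+1})$, so that $|\Lambda_n|\le M$. We consider only $n\ge5L^2$. Write $\gamma_\lambda$ for the shift attached to $\lambda$.

Bondarenko and Seip [BS] proved that every set $V$ of $k\ge100$ positive integers satisfies
$$\sum_{u,v\in V}\frac{\gcd(u,v)}{\sqrt{uv}}\le k\exp\left(C\sqrt{\frac{\ln k\,\ln\ln\ln k}{\ln\ln k}}\right).$$
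We need only the following consequence. For a suitable constant $C_3\ge4$ and $m=\lceil C_3\sqrt L\rceil$,
$$\sum_{u,v\in V}\frac{\gcd(u,v)}{\sqrt{uv}}\le2^m|V|\qquad\text{whenever }|V|\le2^L.\tag{8}$$
Note that $m^2\ge16L$. Set
$$H=\max(1,2^{-10m}M),\qquad\omega=2^{-6L},\qquad\omega_0=2^{-4L^2},\qquad\delta=2^{-D},$$
where $D$ is the least integer with $2^D\ge2^{22}Mm$. It suffices to find $\theta$ with $\|\lambda\theta-\gamma_\lambda\|\ge\delta$ for all $\lambda$.

Call a pair in $\Lambda_n^2$ **resonant** if it is $\omega$-resonant, and **deep** if it is $\omega_0$-resonant.

### 5.2 Counting resonances

**Lemma 6.** For each $n$, the number of resonant pairs is at most $2^{-4m}M^2$, and
$$\sum_{\text{deep pairs}}\frac{2H}{\max(a,b)}\le2^{-4m}M^2.$$

*Proof.* If $H=1$ there are no resonant pairs, so assume $H=2^{-10m}M$.

Consider the graph of $\rho$-resonant pairs, loops included, on any subset of $\Lambda_n$. Let $V$ be the ball of radius $r\ge1$ about a vertex $\lambda_0$, and suppose that
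$$(2r+1)\rho<2^{-(2r+1)L}.\tag{9}$$
Following a shortest path, assign to each $\lambda\in V$ a positive rational $z_\lambda$ whose numerator and denominator are at most $H^r$, and which satisfies $|\ln(\lambda/(z_\lambda\lambda_0))|\le r\rho$. These rationals are distinct because $2r\rho<2^{-L}$.

Suppose $(\lambda,\lambda')\in V^2$ is an edge of type $(a,b)$. The rational $az_\lambda/(bz_{\lambda'})$ has numerator and denominator at most $H^{2r+1}$. Its natural logarithm has modulus at most $(2r+1)\rho$. By (5) and (9), it equals $1$. Clearing denominators in the $z_\lambda$ and applying (8), we obtain
$$\sum_{\text{ordered edges in }V}(ab)^{-1/2}\le2^m|V|.\tag{10}$$

Take first $\rho=\omega$, for which (9) holds with $r=2$. Let $W$ be the number of resonant pairs. By Cauchy–Schwarz there are at least $W^2/M$ walks of length two. At least $W^2/M^2$ of them start at one vertex. Their second steps are distinct ordered edges in the ball of radius $2$ about that vertex. Each term in (10) is at least $1/H$, so
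$$W^2/M^2\le2^mHM=2^{-9m}M^2.$$
This proves the first assertion.

Now take $\rho=\omega_0$, for which (9) holds whenever $r\le L+1$. Let $V_r$ be the ball of radius $r$ about some vertex, and choose the least $r\ge0$ with $|V_{r+1}|\le2|V_r|$. Then $2^r\le|V_r|\le2^L$, so $r\le L$.

Every edge meeting $V_r$ lies in $V_{r+1}$. By (10), these edges contribute at most $2^{m+1}|V_r|$ to the sum of $(ab)^{-1/2}$. Delete $V_r$ and repeat in the remaining graph. The total over all deep pairs is at most $2^{m+1}M$. The sum in the lemma is therefore at most $2^{m+2}HM\le2^{-4m}M^2$. ∎

### 5.3 The sets to be removed

Let $A_n$ be the union of the intervals of level $n+D$ that contain a point $x$ with $\|\lambda x-\gamma_\lambda\|<\delta$ for some $\lambda\in\Lambda_n$. Then
$$A_n\subset\bigcup_{\lambda\in\Lambda_n}Z_\lambda,\qquad Z_\lambda=\{x:\|\lambda x-\gamma_\lambda\|<3\delta\}.\tag{11}$$

We also remove sets on which the resonant pairs that are not deep contribute too much. For such a pair, $\xi=a\lambda-b\lambda'$ satisfies $2^{n-4L^2}\le|\xi|<2^n$. For each integer $s$ with $n-4L^2\le s<n$, let $W_{n,s}$ be the number of these pairs with $2^s\le|\xi|<2^{s+1}$. Summing over the same pairs, with $\varphi$ as in Lemma 4, put
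$$\Psi_{n,s}(x)=\sum\psi(\xi x-\varphi),\qquad\psi(y)=\min(2H,1/\|y\|).$$
We have $\int_0^1\psi=2+2\ln H\le2L$. An interval of length at least $2^{-s}$ contains a full period of each summand. The mean of $\Psi_{n,s}$ over such an interval is therefore at most $4LW_{n,s}$.

Put
$$\sigma(n)=n-11L,\qquad u(n,s)=\min(s+L+2,\ \sigma(n)).$$
Let $Y_{n,s}$ be the union of the intervals of level $u(n,s)$ on which the mean of $\Psi_{n,s}$ exceeds $2^m\cdot4LW_{n,s}$. If $u(n,s)\le s$, this set is empty. Otherwise Markov's inequality gives
$$|Y_{n,s}\cap I|\le2^{-m}|I|\qquad\text{for every interval }I\text{ of level }s.\tag{12}$$

Let $E_t$ be the union of $A_{t-D}$, when defined, and of all $Y_{n,s}$ with $u(n,s)=t$. Define $B_t$ as in Lemma 3, with $d=1$.

### 5.4 A variance estimate

**Lemma 7.** Let $g_n(x)=\sum_{\lambda\in\Lambda_n}F_0(\lambda x-\gamma_\lambda)$ and $\sigma=\sigma(n)$. Then
$$\int_{B_\sigma}g_n^2\le2^{-2m}M^2|B_\sigma|.$$

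*Proof.* We first show that, for each $s$,
$$\int_{B_\sigma}\Psi_{n,s}\le2^m\cdot8LW_{n,s}|B_\sigma|.\tag{13}$$
The set $B_\sigma$ is disjoint from $Y_{n,s}$. If $u(n,s)=\sigma$, then (13) follows directly from the definition of $Y_{n,s}$.

Otherwise $u(n,s)=s+L+2$. On an interval of that level, each $\xi x$ varies by at most $2^{-L-1}\le1/(2H)$. The function $1/\psi$ is $1$-Lipschitz and at least $1/(2H)$, so $\Psi_{n,s}$ varies there by a factor of at most $2$. Hence $\Psi_{n,s}\le2^m\cdot8LW_{n,s}$ pointwise on $[0,1)\setminus Y_{n,s}$, and (13) follows again.

Now expand $g_n^2$ by Lemma 4 with $X=2^n$. The set $B_\sigma$ is a union of intervals of length $2^{11L-n}$. On each of them, each term $T$ has mean of modulus at most $4H^22^{-5L}\le2^{-4m}$.

By Lemma 6, the terms $R$ from deep pairs have total modulus at most $2^{-4m}M^2$ at every point. The other terms $R$ have total modulus at most $\sum_s\Psi_{n,s}$, and $\sum_sW_{n,s}\le2^{-4m}M^2$. Using (13), we get
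$$\int_{B_\sigma}g_n^2\le(2+8L2^m)\,2^{-4m}M^2|B_\sigma|\le2^{-2m}M^2|B_\sigma|.\qquad∎$$

### 5.5 Completion of the proof

We verify the hypothesis of Lemma 3. Fix $t$ and assume (3).

*The auxiliary sets.* If $Y_{n,s}$ is nonempty and $u(n,s)=t$, then $s<t\le s+L+2$ and $s<n\le s+4L^2$. There are at most $8L^3$ such pairs $(n,s)$. By (12) and (3), each satisfies
$$|Y_{n,s}\cap B_{t-1}|\le2^{-m}|B_s|\le2^{-m+(L+2)/m}|B_{t-1}|\le2^{-m/2}|B_{t-1}|.$$
Since $L$ is large and $m\asymp\sqrt L$, their total contribution is at most $|B_{t-1}|/(4m)$.

*The main set.* Let $n=t-D$, $\sigma=\sigma(n)$ and $\tau=n+\log H+3$. Then $\sigma<\tau<t$. Since $D\le\log M+\log m+23$, we have $t-\tau\le11m$ and $t-\sigma\le13L\le m^2$. So (3) gives
$$|B_\tau|\le2^{11}|B_{t-1}|,\qquad|B_\sigma|\le2^m|B_{t-1}|.\tag{14}$$

Let $I$ be an interval of level $\tau$ that meets $Z_\lambda$, where $\lambda\in\Lambda_n$. We have $\lambda|I|\le1/(4H)$ and $3\delta\le1/(4H)$. Hence $\|\lambda x-\gamma_\lambda\|\le1/(2H)$ throughout $I$. By (4),
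$$|I\cap Z_\lambda|\le6\delta2^{-n}=48\delta H|I|\le144\,\delta\int_IF(\lambda x-\gamma_\lambda)\,dx.$$

Sum over $\lambda$ and over the intervals $I\subset B_\tau$. Use (11), the positivity of $F$, and the pointwise bound
$$\sum_{\lambda\in\Lambda_n} F(\lambda x-\gamma_\lambda)\le M+g_n\le2M+g_n^2/M.$$
Since $B_{t-1}\subset B_\tau\subset B_\sigma$, Lemma 7 and (14) give
$$|A_n\cap B_{t-1}|\le144\,\delta\left(2M|B_\tau|+\frac1M\int_{B_\sigma}g_n^2\right)\le144(2^{12}+1)\,\delta M\,|B_{t-1}|\le\frac{|B_{t-1}|}{4m}.$$

Together, the two estimates give $|E_t\cap B_{t-1}|\le|B_{t-1}|/(2m)$. Lemma 3 now provides a point $\theta\in\bigcap_t\overline{B_t}$.

For $\lambda\in\Lambda_n$, the inequality $\|\lambda x-\gamma_\lambda\|\ge\delta$ holds on $B_{n+D}$, and hence on its closure. It therefore holds at $\theta$ for every $\lambda$. Since $\delta\gg1/(M\sqrt{\log(1/\varepsilon)})$, Theorem A follows. ∎
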